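\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\Hom{\operatorname{Hom}}
\def\Ind{\operatorname{Ind}}
\def\Irr{\operatorname{Irr}}
\def\GL{\mathrm{GL}}
\def\rG{\mathrm{G}}
\def\rH{\mathrm{H}}
\def\rI{\mathrm{I}}
\def\rL{\mathrm{L}}
\def\rZ{\mathrm{Z}}
\def\rmm{\mathrm{m}}
\def\tG{\widetilde{\mathrm G}}
\def\CC{\mathbb{C}}

\begin{document}

\title[The non-tempered Gan--Gross--Prasad conjecture]
{The non-tempered Gan--Gross--Prasad conjecture:\\ Fourier--Jacobi case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 22E50, Secondary 11F27, 11F70}
\keywords{Gan--Gross--Prasad conjecture, Fourier--Jacobi model, Arthur parameter, theta correspondence}

\begin{abstract}
We prove the non-tempered Gan--Gross--Prasad conjecture for Fourier--Jacobi models of $p$-adic symplectic, metaplectic and unitary groups. Using the doubling method, we identify every Fourier--Jacobi multiplicity with a Bessel multiplicity of two theta lifts to large groups. We then appeal to the Bessel case, recently established by Chen, Chong and Wang.
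\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Throughout, $F$ is a finite extension of $\mathbb Q_p$, and $E$ is either $F$ or a quadratic field extension of $F$. Let $c$ generate $\mathrm{Gal}(E/F)$, and let $\nu$ be the normalized absolute value of $E$. Fix a non-trivial additive character $\psi$ of $F$. If $E\neq F$, fix a character $\mu$ of $E^\times$ that extends the quadratic character of $F^\times$ attached to $E/F$. If $E=F$, put $\mu=1$.

For a skew-Hermitian space $W$ over $E$, let $\rG(W)$ be its isometry group. Let $\tG(W)$ be the metaplectic double cover of $\rG(W)$ if $E=F$, and $\rG(W)$ itself otherwise. Representations are smooth, those of metaplectic groups are genuine, and $\Irr$ denotes the set of classes of irreducible ones. The pair $(\psi,\mu)$ determines a Weil representation $\omega_0$ of $\tG(W)$.

Let $W$ and $W'$ belong to the same Witt tower. For $\pi\in\Irr(\rG(W))$ and $\pi'\in\Irr(\tG(W'))$, let $\rmm(\pi,\pi')$ be the dimension of the space of Fourier--Jacobi functionals on $\pi^\vee\boxtimes\pi'$, as defined in \cite[Section 12]{GGP1}. In the basic case $W=W'$,
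\begin{equation}\label{defm}
 \rmm(\pi,\pi')=\dim\Hom_{\rG(W)}(\pi'\otimes\omega_0^\vee,\pi).
\end{equation}
This number is at most one \cite{Su,GGP1}.

We use the local Langlands correspondence for classical groups in the form given in \cite{GGP1,AG}. For metaplectic groups it is the correspondence attached to $\psi$ in \cite{GSa}. It labels each irreducible representation by an L-parameter and a character of a component group. In \cite[Section 17]{GGP1}, root numbers are used to attach a distinguished character to each pair of L-parameters. We say that $(\pi,\pi')$ satisfies the \emph{root number condition} if $\pi^\vee\boxtimes\pi'$ is labelled by this character.

Write an Arthur parameter as $M=\bigoplus_{i\geq1}M_i\boxtimes S_i$. Here $M_i$ is a bounded representation of the Weil--Deligne group of $E$, and $S_i$ is the irreducible representation of $\mathrm{SL}_2(\CC)$ of dimension $i$. The associated L-parameter is
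\[
 \phi_M:=\bigoplus_{i\geq1}\ \bigoplus_{j=1}^{i}M_i\otimes\nu^{\frac{i+1}2-j}.
\]
Following \cite{GGP2}, a pair $(M,N)$ is called \emph{relevant} if there are decompositions $M_i=M_i^+\oplus M_i^-$ and $N_i=N_i^+\oplus N_i^-$ such that
\[
 M_i^+\cong N_{i+1}^-\quad\textrm{and}\quad N_i^+\cong M_{i+1}^-\qquad\textrm{for all }i\geq1.
\]
The following is the Fourier--Jacobi case of the conjecture formulated by Gan, Gross and Prasad in \cite[Section 6]{GGP2}.

\vskip 5pt
\noindent{\bf\underline{The Non-tempered Gan--Gross--Prasad Conjecture}}
\vskip 5pt

\noindent Suppose that $\pi$ and $\pi'$ have L-parameters $\phi_M$ and $\phi_N$. Then $\rmm(\pi,\pi')\neq0$ if and only if $(M\otimes\mu,N)$ is relevant and $(\pi,\pi')$ satisfies the root number condition.
\vskip 5pt

For tempered parameters, relevance is automatic. The conjecture is then a theorem of Gan and Ichino \cite{GI2} when $E\neq F$, and of Atobe \cite{At} when $E=F$. The analogue for general linear groups was proved by Chan \cite{Ch}, after work of Gan--Gross--Prasad \cite{GGP2} and Gurevich \cite{Gu}. The Bessel case, which concerns orthogonal and Hermitian spaces, was proved very recently by Chen, Chong and Wang \cite{CCW}; we recall their result as Theorem \ref{T:bessel}. As far as we know, the Fourier--Jacobi case has remained open outside special families of parameters.

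In \cite{GI2,At}, the tempered Fourier--Jacobi case is deduced from the Bessel case through theta lifts between groups of almost equal rank. A see-saw identity involves big theta lifts, and that argument depends on their irreducibility. For non-tempered representations, big theta lifts of almost equal rank can be reducible. This already happens for the trivial representation of a symplectic group.

We get around this with the method by which Gan--Takeda \cite{GT} and Gan--Sun \cite{GS} proved Howe duality. They pair a theta lift for a Weil representation with a theta lift for its contragredient, and compute the pairing on a degenerate principal series of the doubled group. Only the open orbit contributes, unless the representation lies on the boundary. In their setting one leaves the boundary by passing to Jacquet modules. In ours the second member of the dual pair is at our disposal, and enlarging it moves the boundary away from any given representation.

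To state the outcome, put $n:=\dim W$, and put $\epsilon_0:=1$ if $E=F$ and $\epsilon_0:=0$ otherwise. Let $V$ be a Hermitian space over $E$, which we always take to have trivial discriminant when $E=F$. Let $\rH(V)$ be its isometry group, and let $\rH^\circ(V)$ be the corresponding special orthogonal or unitary group. Define the \emph{level} of $V$ to be
\[
 l:=\dim V-n-\epsilon_0,
\]
and let $\kappa\in\{0,1\}$ be its parity. The partner of $\rH(V)$ in the dual pair is $\rG(W)$ if $l$ is odd, and $\tG(W)$ if $l$ is even. We use the Weil representation $\omega_V$ attached to $\psi$ and to the splitting characters
\begin{equation}\label{splitting}
 \chi_W=\chi:=\mu^n,\qquad \chi_V=\chi\mu^{-\kappa},
\end{equation}
with the conventions of \cite{GI1,AG}. Write $\Theta_V$ and $\theta_V$ for the big and small theta lifts to $\rH(V)$, and $\Theta_W$ for the big theta lift in the other direction.

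We call $V$ \emph{large} for an irreducible representation $\pi$ if $l\geq n+3$ and $\frac{l-1}2>|e|$ for the real exponent $e$ of every supercuspidal representation of a general linear group in the cuspidal support of $\pi$. Finally, let $L$ be the Hermitian line with form $-1$. With the splitting character $\mu^{-1}$, it gives the Weil representation $\omega_0^\vee$ of $\tG(W)$.

The main new ingredient is the next theorem, which applies to all irreducible representations.

\begin{thm}\label{T:transfer}
Let $\pi\in\Irr(\rG(W))$ and $\pi'\in\Irr(\tG(W))$. Let $V'$ have even level, and put $V:=V'\oplus L$. Assume that $V$ is large for $\pi$ and that $V'$ is large for $\pi'$. Then $\sigma:=\Theta_V(\pi)$ and $\sigma':=\Theta_{V'}(\pi')$ are irreducible, they remain irreducible on $\rH^\circ(V)$ and $\rH^\circ(V')$, and
\[
 \rmm(\pi,\pi')=\dim\Hom_{\rH^\circ(V')}(\sigma,\sigma').
\]
\end{thm}

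Combining it with \cite{CCW}, we obtain our main result.

\begin{thm}\label{T:main}
The non-tempered Gan--Gross--Prasad conjecture holds for Fourier--Jacobi models of every corank, both for symplectic--metaplectic groups and for unitary groups.
\end{thm}

Thus the sum of the multiplicities $\rmm(\pi,\pi')$ over the Vogan L-packet attached to $(M,N)$ is $1$ if $(M\otimes\mu,N)$ is relevant, and $0$ otherwise.

We shall prove Theorem \ref{T:main} in a form that does not mention root numbers. Let $\pi$ be the Langlands quotient of $\delta_1\times\cdots\times\delta_r\rtimes\tau$, where $\tau$ is tempered and $\delta_1\times\cdots\times\delta_r$ is a representation of $\GL_k(E)$. Choose a unitary supercuspidal representation $\rho$ of $\GL_k(E)$ that is not conjugate self-dual, and put $\pi_{\mathrm t}:=\rho\rtimes\tau$. If $k=0$, put $\pi_{\mathrm t}:=\pi$. Then $\pi_{\mathrm t}$ is an irreducible tempered representation of the same group as $\pi$. We call it a \emph{tempered companion} of $\pi$.

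\begin{prop}\label{P:main}
Suppose that $\pi\in\Irr(\rG(W))$ and $\pi'\in\Irr(\tG(W))$ have L-parameters $\phi_M$ and $\phi_N$. Then
\[
 \rmm(\pi,\pi')=
 \begin{cases}
 \rmm(\pi_{\mathrm t},\pi'_{\mathrm t}),&\textrm{if $(M\otimes\mu,N)$ is relevant;}\\
 0,&\textrm{otherwise.}
 \end{cases}
\]
\end{prop}

\vskip 5pt
\noindent{\bf\underline{Proof of (Proposition \ref{P:main} $\Longrightarrow$ Theorem \ref{T:main})}}
\vskip 5pt

Assume first that $W=W'$. By \cite{GI2,At}, $\rmm(\pi_{\mathrm t},\pi'_{\mathrm t})\neq0$ exactly when $(\pi_{\mathrm t},\pi'_{\mathrm t})$ satisfies the root number condition. By Lemma \ref{L:label} below, this happens exactly when $(\pi,\pi')$ satisfies it. So the conjecture holds in this case.

In general, let $2k=|\dim W-\dim W'|>0$. Choose a unitary supercuspidal representation $\rho$ of $\GL_k(E)$, no unramified twist of which is conjugate self-dual. Choose it also outside the finitely many inertial classes obtained from the cuspidal supports of $\pi$ and $\pi'$ by conjugation, duality and twisting by $\mu^{\pm1}$. Replace the representation of the smaller group by its induction with $\rho$, which is irreducible.

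By \cite[Theorem 16.1]{GGP1}, this replacement preserves the multiplicity. It adds to the Arthur parameter two summands of the form $P\boxtimes S_1$, where $P$ is unrelated to the other parameter, so it preserves relevance. By Lemma \ref{L:label}, it preserves the root number condition. We are thus back in the basic case. \qed

\vskip 10pt
\noindent{\bf Remarks}: (a) Theorem \ref{T:transfer} uses neither \cite{CCW} nor the local Langlands correspondence. Theorem \ref{T:main} uses both. Like the conjecture, it concerns the L-packets attached to Arthur parameters. We make no claim about the other members of Arthur packets, beyond the reduction provided by Theorem \ref{T:transfer}.

(b) The irreducibility of $\Theta_V(\pi)$ for large $V$ is due to Chen and Zou \cite{CZ}. We give a proof by doubling, which starts from their Ext-vanishing theorem. The Langlands data in Proposition \ref{P:data} are a special case of the results of Baki\'c and Hanzer \cite{BH}. We include the short argument needed in our range.

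(c) The see-saw that we use is that of \cite{GI2,At}. Gan and Ichino \cite{GI3} transferred a global multiplicity problem by means of theta lifts to large groups. For real symplectic and metaplectic groups, Fourier--Jacobi models are studied through irreducible big theta lifts in \cite{CCZ}.

\section{\bf The doubling method}\label{S:double}

Fix $V$, and let $G\times H$ be the corresponding dual pair, with $H=\rH(V)$. In this section $\omega$ is the Weil representation attached to any additive character and any pair $(\chi_V,\chi_W)$ of unitary splitting characters. Its contragredient $\omega^\vee$ is the Weil representation attached to the inverse characters. So every statement about $\omega$ applies equally to $\omega^\vee$.

For a representation $\Pi$ of $G$ of finite length, put
\[
 \Theta_\omega(\Pi):=(\omega\otimes\Pi^\vee)_G,
\]
where the subscript denotes coinvariants. This is a representation of $H$ of finite length, and $\Theta_\omega(\Pi)^\vee$ is the space of $H$-smooth vectors in $\Hom_G(\omega,\Pi)$. For irreducible $\pi$, let $\theta_\omega(\pi)$ be the maximal semisimple quotient of $\Theta_\omega(\pi)$. We use Howe duality in the following form \cite{GT}, \cite[Theorem 1.2]{GS}.

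\begin{lem}\label{L:howe}
For $\pi\in\Irr(G)$, the representation $\theta_\omega(\pi)$ is irreducible or zero, and $\theta_\omega(\pi)^\vee\cong\theta_{\omega^\vee}(\pi^\vee)$.
\end{lem}

If $l\geq n+3$, then $V$ has Witt index at least $n$. We are then in the stable range, and $\theta_\omega(\pi)\neq0$ for every $\pi$ \cite{Ku2}.

Let $G^\square$ be the group of the same type as $G$ attached to the doubled space $W\oplus W^-$. Let $P^\triangle$ be the stabilizer of the diagonal, and put
\[
 \rI(s):=\Ind_{P^\triangle}^{G^\square}\chi_V|{\det}|_E^s.
\]
Parabolic induction is normalized. For metaplectic groups it includes the usual genuine character attached to the additive character.

\begin{lem}\label{L:rallis}
Assume that $l\geq n+3$. Up to a unitary character of the second factor, the representation $(\omega\boxtimes\omega^\vee)_H$ of $G\times G$ is isomorphic to the restriction of $\rI(l/2)$.
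\end{lem}

\begin{proof}
Up to such a character, $\omega\boxtimes\omega^\vee$ is the restriction of the Weil representation of $G^\square\times H$. By Rallis's theorem \cite[Chapter 3, Theorem IV.7]{MVW}, the $H$-coinvariants of the latter form a non-zero subrepresentation of $\rI(l/2)$. The representation $\rI(s)$ is irreducible for real $s>\frac{n+\epsilon_0}2$; see \cite[Section 7]{GI1} and the references given there.
\end{proof}

Let $q$ be the Witt index of $W$. For $0\leq t\leq q$, let $P_t\subset G$ be the stabilizer of a totally isotropic subspace of dimension $t$. Its Levi factor is built from $\GL_t(E)$ and a smaller group $G_t$. The orbits of $G\times G$ on $P^\triangle\backslash G^\square$ give the Kudla--Rallis filtration \cite[Section 1]{KR}, \cite[Section 3]{GT}.

\begin{lem}\label{L:filtration}
The restriction of $\rI(s)$ to $G\times G$ has an increasing filtration with successive quotients $R_0(s),\dots,R_q(s)$. Up to a unitary character of the second factor,
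\[
 R_t(s)\cong\Ind_{P_t\times P_t}^{G\times G}\Bigl(\bigl(\chi_V|{\det}|_E^{s+\frac t2}\boxtimes\chi_V|{\det}|_E^{s+\frac t2}\bigr)\otimes C_c^\infty(G_t)\Bigr).
\]
Here only genuine functions are taken in the metaplectic case. The subrepresentation $R_0(s)$ is a twist of the regular representation of $G$.
\end{lem}

\noindent{\bf\underline{Definition}:} A representation $\pi\in\Irr(G)$ \emph{lies on the boundary} of $\rI(s)$ if $\Hom_G(R_t(s),\pi)\neq0$ for some $t>0$, where $G$ acts through the first factor.
\vskip 5pt

\begin{lem}\label{L:off}
If $V$ is large for $\pi$, then $\pi$ does not lie on the boundary of $\rI(l/2)$.
\end{lem}

\begin{proof}
Suppose that $\Hom_G(R_t(l/2),\pi)\neq0$ with $t>0$. By Bernstein's second adjointness, the character $\chi_V|{\det}|_E^{(l+t)/2}$ of $\GL_t(E)$ embeds in the Jacquet module of $\pi$ for the parabolic subgroup opposite to $P_t$. The cuspidal support of this character contains $\chi_V\nu^{\frac{l-1}2+t}$. This is impossible when $V$ is large for $\pi$.
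\end{proof}

\begin{prop}\label{P:double}
Assume that $V$ is large for $\pi\in\Irr(G)$, and put $\sigma:=\theta_\omega(\pi)$.
\begin{itemize}
\item[(a)] The natural map $(\Theta_\omega(\pi)\otimes\omega^\vee)_H\to(\sigma\otimes\omega^\vee)_H$ is an isomorphism, and both sides are isomorphic to $\pi^\vee$.
\item[(b)] The big theta lift $(\omega\otimes\sigma^\vee)_H$ of $\sigma$ back to $G$ is isomorphic to $\pi$.
\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{L:howe}, $\pi^\vee\boxtimes\sigma^\vee$ is a quotient of $\omega^\vee$. Hence there are surjections
\begin{equation}\label{surj}
 (\Theta_\omega(\pi)\otimes\omega^\vee)_H\twoheadrightarrow(\sigma\otimes\omega^\vee)_H\twoheadrightarrow\pi^\vee.
\end{equation}
Take the two coinvariants in the opposite order and apply Lemma \ref{L:rallis}. This identifies the first term of \eqref{surj}, up to a twist, with $(\rI(l/2)\otimes\pi^\vee)_G$, where $G$ acts on $\rI(l/2)$ through the first factor.

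The linear dual of $(R_t(l/2)\otimes\pi^\vee)_G$ is $\Hom_G(R_t(l/2),\pi)$. This vanishes for $t>0$, by Lemma \ref{L:off}. Since coinvariants are right exact, $(\rI(l/2)\otimes\pi^\vee)_G$ is a quotient of $(R_0(l/2)\otimes\pi^\vee)_G$. The latter is irreducible, because $R_0(l/2)$ is a twist of the regular representation. So both maps in \eqref{surj} are isomorphisms, which proves (a).

For (b), apply (a) to $\omega^\vee$ and $\pi^\vee$, and use $\theta_{\omega^\vee}(\pi^\vee)\cong\sigma^\vee$.
\end{proof}

\section{\bf Some induced representations}\label{S:induced}

By a \emph{datum} for a classical group we mean a sequence $(\delta_1,\dots,\delta_r;\tau)$ with the following properties:
\begin{itemize}
\item the $\delta_i$ are irreducible essentially square-integrable representations of general linear groups over $E$, with real exponents $e_1\geq\cdots\geq e_r\geq0$;
\item no $\delta_i$ is conjugate self-dual;
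\item $\tau$ is an irreducible tempered representation of a smaller group in the same tower.
\end{itemize}
We call $\tau$ the \emph{tempered term}. The $\delta_i$ of exponent zero induce irreducibly with $\tau$. So $\delta_1\times\cdots\times\delta_r\rtimes\tau$ is a standard module, and we write $\rL(\delta_1,\dots,\delta_r;\tau)$ for its unique irreducible quotient. Allowing exponent zero is convenient, because a representation and its tempered companion then have data with the same tempered term.

The root number condition also makes sense in the Bessel case. If $V'\subset V$ is non-degenerate of codimension one, we say that a pair $(\sigma,\sigma')$ of irreducible representations of $\rH^\circ(V)$ and $\rH^\circ(V')$ satisfies it if $\sigma\boxtimes{\sigma'}^\vee$ is labelled by the distinguished character. The next lemma is the standard observation by which generic parameters are reduced to tempered ones.

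\begin{lem}\label{L:label}
Consider pairs of irreducible representations given by data, either in the Fourier--Jacobi case for a fixed Witt tower, or in the Bessel case for fixed $V'\subset V$. Whether such a pair satisfies the root number condition depends only on the two tempered terms.
\end{lem}

\begin{proof}
The L-parameter of $\rL(\delta_1,\dots,\delta_r;\tau)$ is $\phi_\tau\oplus P\oplus{}^cP^\vee$, where $P$ has no conjugate self-dual constituent. Its component group is that of $\phi_\tau$, and the label of the representation is that of $\tau$. The contragredient has a datum with tempered term $\tau^\vee$. So it suffices to check that the distinguished character does not change when $P\oplus{}^cP^\vee$ is added to one of the parameters.

Represent an element of a component group by an involution that is trivial on the added summands, and let $A$ be its $(-1)$-eigenspace. Let $B$ be the other parameter. In the recipe of \cite[Sections 6 and 17]{GGP1}, the value of the character depends only on $A$ and $B$. We add $P\oplus{}^cP^\vee$ to $B$.

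If $E\neq F$, the value is the root number of a twist of $A\otimes B$ by a conjugate self-dual character, taken with respect to an additive character of $E/F$. It is multiplied by the root number of a representation of the form $Q\oplus{}^cQ^\vee$, which equals $1$.

If $E=F$, then $\dim A$ is even. After adding a trivial summand to $B$ if its dimension is odd, the value is
\[
 \epsilon(A\otimes B)\,\det A(-1)^{\dim B/2}\,\det B(-1)^{\dim A/2}.
\]
The first factor is multiplied by $\det(A\otimes P)(-1)=\det A(-1)^{\dim P}$. The second is multiplied by the same sign, and the third is unchanged.
\end{proof}

Now let $\chi$ be a conjugate self-dual character of $E^\times$. For a finite set $J=\{j_0,j_0+1,\dots,j_1\}$ of real numbers, let $\rZ(J)$ be the Langlands quotient of $\chi\nu^{j_1}\times\cdots\times\chi\nu^{j_0}$. It is a character of a general linear group. If $J$ is cut into an upper part $J''$ and a lower part $J'$, then $\rZ(J)$ is a quotient of $\rZ(J'')\times\rZ(J')$.

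We need the following irreducibility criterion \cite{BLM}. If $\delta$ is irreducible and essentially square-integrable, then $\rZ(J)\times\delta$ is irreducible unless the two segments are juxtaposed. This means that $\delta$ has cuspidal support $\chi\nu^a,\chi\nu^{a+1},\dots,\chi\nu^b$, with
\begin{equation}\label{juxt}
 b+1=j_0\qquad\textrm{or}\qquad a=j_1+1.
\end{equation}
When the product is irreducible, it is isomorphic to $\delta\times\rZ(J)$.

\begin{prop}\label{P:reorder}
Let $(\delta_1,\dots,\delta_r;\tau)$ be a datum. Assume that $j_0\in\{\frac12,1\}$, and that $j_1$ exceeds all the exponents in the cuspidal supports of the $\delta_i$. Then
\[
 \delta_1\times\cdots\times\delta_r\times\rZ(J)\rtimes\tau
\]
is a quotient of the standard module of the datum obtained by inserting the characters $\chi\nu^j$, $j\in J$.
\end{prop}

\begin{proof}
For $x\in\mathbb R\cup\{\infty\}$, put $J_x:=\{j\in J\mid j\leq x\}$. We claim that $\rZ(J_x)\times\delta_i$ is irreducible whenever $x\geq e_i$. We may assume that $J_x$ is non-empty and that $\delta_i$ has cuspidal support $\chi\nu^a,\dots,\chi\nu^b$, so that $a\leq e_i\leq b$.

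If $b+1=j_0$, then $0\leq e_i\leq b\leq0$. This forces $\delta_i=\chi$, which is excluded in a datum. Next, either $\max J_x=j_1>a$, or else $\max J_x+1>x\geq a$. In both cases $a\neq\max J_x+1$. So neither equality in \eqref{juxt} holds for $J_x$, and the claim follows.

Put $e_0:=\infty$, and for $1\leq i\leq r+1$ put
\[
 A_i:=\delta_i\times\cdots\times\delta_r\times\rZ(J_{e_{i-1}}).
\]
Let $i\leq r$. By the claim, $\rZ(J_{e_{i-1}})$ can be moved to the front of $A_i$. It is a quotient of $\rZ(J_{e_{i-1}}\setminus J_{e_i})\times\rZ(J_{e_i})$. By the claim again, $\rZ(J_{e_i})$ can be moved back to the end. This gives a surjection
\[
 \rZ(J_{e_{i-1}}\setminus J_{e_i})\times\delta_i\times A_{i+1}\twoheadrightarrow A_i.
\]
Compose these surjections, and write each factor $\rZ(\cdot)$ as a quotient of a product of characters with decreasing exponents. We find that $A_1$ is a quotient of the product of the $\delta_i$ and the $\chi\nu^j$, arranged so that the exponents do not increase.
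\end{proof}

\section{\bf Induced representations and large theta lifts}\label{S:theta}

We keep the notation of Section \ref{S:double}, and put $\xi:=\chi_V^{-1}\chi_W$. When the same number of hyperbolic planes is removed from $W$ and $V$, the level and the splitting characters are unchanged. We use the same symbols for the theta lifts of the smaller pair. If the smaller Hermitian space does not exist, the lift is understood to be zero.

The following facts are proved in \cite[Section 5]{CZ}, by means of Kudla's filtration of the Jacquet modules of $\omega$. The hypothesis there is that $\chi_V\nu^{\pm\frac{l+1}2}$ does not occur in the cuspidal support, and it holds when $V$ is large.

\begin{lem}\label{L:CZ}
Assume that $V$ is large for $\pi\in\Irr(G)$. Let $\mathcal C$ be the category of representations of finite length whose irreducible subquotients all have the cuspidal support of $\pi$.
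\begin{itemize}
\item[(a)] The contravariant functor $\Theta_\omega$ is exact on $\mathcal C$.
\item[(b)] If $\Pi=\rho_1\times\cdots\times\rho_r\rtimes\pi_0$ belongs to $\mathcal C$, with all $\rho_i$ and $\pi_0$ irreducible and supercuspidal, then
\[
 \Theta_\omega(\Pi)\cong{}^c\rho_1^\vee\xi\times\cdots\times{}^c\rho_r^\vee\xi\rtimes\Theta_\omega(\pi_0).
\]
\end{itemize}
\end{lem}

\begin{prop}\label{P:irred}
If $V$ is large for $\pi\in\Irr(G)$, then $\Theta_\omega(\pi)$ is irreducible.
\end{prop}

\begin{proof}
Write $\pi$ as a quotient of a representation $\Pi$ as in Lemma \ref{L:CZ}(b). By Lemma \ref{L:CZ}(a), $\Theta_\omega(\pi)$ embeds in $\Theta_\omega(\Pi)$.

The big theta lift of a supercuspidal representation is irreducible or zero \cite{Ku1,MVW}. So Lemma \ref{L:howe} gives $\Theta_{\omega^\vee}(\pi_0^\vee)\cong\Theta_\omega(\pi_0)^\vee$. Apply Lemma \ref{L:CZ}(b) both to $(\omega,\Pi)$ and to $(\omega^\vee,\Pi^\vee)$. In the second case $\xi$ is replaced by $\xi^{-1}$, and we conclude that $\Theta_\omega(\Pi)\cong\Theta_{\omega^\vee}(\Pi^\vee)^\vee$. Thus there is an injective $H$-map
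\[
 \iota:\Theta_\omega(\pi)\hookrightarrow\Theta_{\omega^\vee}(\Pi^\vee)^\vee\subset\Hom_G(\omega^\vee,\Pi^\vee).
\]

By adjunction, $\iota$ corresponds to a $G$-map $(\Theta_\omega(\pi)\otimes\omega^\vee)_H\to\Pi^\vee$. By Proposition \ref{P:double}(a), this map factors through $(\theta_\omega(\pi)\otimes\omega^\vee)_H$. Hence $\iota$ vanishes on the kernel of $\Theta_\omega(\pi)\to\theta_\omega(\pi)$. Since $\iota$ is injective, this kernel is zero.
\end{proof}

From now on the splitting characters are those of \eqref{splitting}, so that $\xi=\mu^\kappa$. We recall two more known results.

The first is a consequence of Kudla's filtration \cite[Section 5]{AG}, \cite[Section 3]{BH}. Let $\pi$ be an irreducible quotient of $\delta\rtimes\pi_1$, where $\pi_1$ is irreducible and $\delta$ is an irreducible essentially square-integrable representation of $\GL_k(E)$. Then $\Theta_V(\pi)$ is a quotient of $\delta\xi\rtimes\Theta_V(\pi_1)$, unless $\delta$ is the twist of the Steinberg representation by $\chi_V\nu^{-(l+k)/2}$. For $l\geq0$ the exceptional exponent is negative. Iterating, we obtain the following lemma, in which $V$ need not be large.

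\begin{lem}\label{L:kudla}
If $l\geq0$ and $\pi=\rL(\delta_1,\dots,\delta_r;\tau)$, then $\Theta_V(\pi)$ is a quotient of
\[
 \delta_1\xi\times\cdots\times\delta_r\xi\rtimes\Theta_V(\tau).
\]
\end{lem}

The second concerns the levels $0$ and $1$. We say that an irreducible representation \emph{occurs early} in the Witt tower of $V$ if it has a non-zero theta lift to the member of this tower of level $\kappa$. The level is always measured with respect to the skew-Hermitian space of the representation in question. For the following statements, see \cite{SZ}, \cite{GSa}, \cite[Appendix C]{GI1} and \cite[Section 4]{AG}.

\begin{lem}\label{L:small}
{\rm (a)} There are two Witt towers of even level, and every irreducible representation of $\tG(W)$ occurs early in exactly one of them.

{\rm (b)} Let $\tau$ be tempered and occur early in a given tower. Then its small theta lift $\tau^\flat$ of level $\kappa$ is tempered. The L-parameter of $\tau^\flat$ is $\phi_\tau\otimes\xi$ if $\kappa=0$, and $(\phi_\tau\otimes\xi)\oplus\chi$ if $\kappa=1$.
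\end{lem}

By Lemma \ref{L:kudla}, if $\rL(\delta_1,\dots,\delta_r;\tau)$ occurs early in a tower, then so does $\tau$.

\begin{prop}\label{P:data}
Let $\pi=\rL(\delta_1,\dots,\delta_r;\tau)$. Assume that $V$ is large for $\pi$, and that $\tau$ occurs early in the tower of $V$. Then $\Theta_V(\pi)$ has a datum with tempered term $\tau^\flat$, whose other terms are
\[
 \delta_1\xi,\dots,\delta_r\xi\qquad\textrm{and}\qquad\chi\nu^j\quad\bigl(j\in J:=\{\tfrac{\kappa+1}2,\tfrac{\kappa+3}2,\dots,\tfrac{l-1}2\}\bigr).
\]
Consequently, if $\pi$ has L-parameter $\phi_M$, then $\Theta_V(\pi)$ has the L-parameter associated with $(M\otimes\xi)\oplus(\chi\boxtimes S_l)$.
\end{prop}

\begin{proof}
We begin with $\tau$, and work with the smaller dual pair on which it lives. Put $t:=\frac{l-\kappa}2$, and consider the stabilizer of a $t$-dimensional totally isotropic subspace of the Hermitian space. The top piece of Kudla's filtration \cite{Ku1} shows that the corresponding Jacquet module of the Weil representation has the quotient
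\[
 \chi|{\det}|_E^{\frac{t-l}2}\boxtimes(\textrm{the Weil representation of level }\kappa).
\]
By Frobenius reciprocity, there is a non-zero map
\[
 \Theta_V(\tau)\longrightarrow\chi|{\det}|_E^{\frac{t-l}2}\rtimes\tau^\flat\ \subset\ \chi\nu^{-\frac{l-1}2}\times\cdots\times\chi\nu^{-\frac{\kappa+1}2}\rtimes\tau^\flat.
\]
The source is irreducible by Proposition \ref{P:irred}. It is therefore the unique irreducible subrepresentation of the last module, namely $\rL(\chi\nu^{\frac{l-1}2},\dots,\chi\nu^{\frac{\kappa+1}2};\tau^\flat)$. Since $\rZ(J)\rtimes\tau^\flat$ is a non-zero quotient of the corresponding standard module, it maps onto $\Theta_V(\tau)$.

Lemma \ref{L:kudla} now shows that $\Theta_V(\pi)$ is a quotient of
\[
 \delta_1\xi\times\cdots\times\delta_r\xi\times\rZ(J)\rtimes\tau^\flat.
\]
By Proposition \ref{P:reorder}, it is a quotient of the standard module of the asserted datum. It is irreducible by Proposition \ref{P:irred}, so it is the Langlands quotient. The statement about L-parameters follows from Lemma \ref{L:small}(b).
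\end{proof}

\section{\bf Proofs of Theorem \ref{T:transfer} and Proposition \ref{P:main}}

Let $V'$ have even level, and put $V=V'\oplus L$. When $E=F$, the space $V$ again has trivial discriminant. By \eqref{splitting}, the restriction of $\omega_V$ to $\rG(W)\times\rH(V')$ is $\omega_{V'}\otimes\omega_0^\vee$. Consider the see-saw
\[
\xymatrix{\tG(W)\times\tG(W)\ar@{-}[d]\ar@{-}[dr]&\rH(V)\ar@{-}[d]\\ \rG(W)\ar@{-}[ur]&\rH(V')\times\rH(L).}
\]
For $\pi\in\Irr(\rG(W))$ and $\sigma'\in\Irr(\rH(V'))$, computing $\Hom_{\rG(W)\times\rH(V')}(\omega_V,\pi\boxtimes\sigma')$ in two ways gives
\begin{equation}\label{seesaw}
 \Hom_{\rG(W)}(\Theta_W(\sigma')\otimes\omega_0^\vee,\pi)\cong\Hom_{\rH(V')}(\Theta_V(\pi),\sigma').
\end{equation}

To pass from orthogonal to special orthogonal groups, we use the following consequence of the conservation relation \cite{SZ}.

\begin{lem}\label{L:det}
Let $E=F$, and let $U$ be a quadratic space with $\dim U>\dim W$. If $\varsigma\in\Irr(\rH(U))$ satisfies $\Theta_W(\varsigma)\neq0$, then $\Theta_W(\varsigma\otimes\det)=0$. In particular $\varsigma\not\cong\varsigma\otimes\det$, so $\varsigma$ remains irreducible on $\rH^\circ(U)$.
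\end{lem}

\begin{proof}
The dimensions of the symplectic spaces at which $\varsigma$ and $\varsigma\otimes\det$ first occur add up to $2\dim U$. They cannot both be at most $\dim W$.
\end{proof}

\noindent{\bf\underline{Proof of Theorem \ref{T:transfer}}}
\vskip 5pt

By Proposition \ref{P:irred}, $\sigma=\Theta_V(\pi)$ and $\sigma'=\Theta_{V'}(\pi')$ are irreducible. By Proposition \ref{P:double}(b), $\Theta_W(\sigma')\cong\pi'$. So \eqref{defm} and \eqref{seesaw} give
\[
 \rmm(\pi,\pi')=\dim\Hom_{\rH(V')}(\sigma,\sigma').
\]
This is the assertion when $E\neq F$. When $E=F$, Lemma \ref{L:det} shows that $\sigma$ and $\sigma'$ remain irreducible on the special orthogonal groups. Moreover,
\[
 \Hom_{\rH^\circ(V')}(\sigma,\sigma')=\Hom_{\rH(V')}(\sigma,\sigma')\oplus\Hom_{\rH(V')}(\sigma,\sigma'\otimes\det).
\]
The last summand is zero, by Lemma \ref{L:det} and by \eqref{seesaw} applied to $\sigma'\otimes\det$. \qed

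\vskip 10pt

We now state the Bessel case in the form in which we use it. The bound on the dimension is the multiplicity one theorem of \cite{AGRS,Wa}.

\begin{thm}[Chen--Chong--Wang \cite{CCW}]\label{T:bessel}
Let $V'\subset V$ be non-degenerate of codimension one. Let $\sigma$ and $\sigma'$ be irreducible representations of $\rH^\circ(V)$ and $\rH^\circ(V')$, whose L-parameters are associated with Arthur parameters $\widetilde M$ and $\widetilde N$. Then $\Hom_{\rH^\circ(V')}(\sigma,\sigma')$ has dimension one if $(\widetilde M,\widetilde N)$ is relevant and $(\sigma,\sigma')$ satisfies the root number condition. Otherwise it is zero.
\end{thm}

\begin{lem}\label{L:relevant}
Let $l\geq2$, and assume that $M_i=N_i=0$ for all $i\geq l-1$. Then the pair
\[
 (\widetilde M,\widetilde N):=\bigl(M\oplus(\chi\boxtimes S_l),\ N\oplus(\chi\boxtimes S_{l-1})\bigr)
\]
is relevant if and only if $(M,N)$ is relevant.
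\end{lem}

\begin{proof}
Suppose that we are given decompositions showing that $(\widetilde M,\widetilde N)$ is relevant. Since $\widetilde N_{l+1}=0$, we have $\widetilde M_l^+=0$. Hence $\widetilde M_l^-=\chi$, and so $\widetilde N_{l-1}^+=\chi$ and $\widetilde N_{l-1}^-=0$. The two added summands are thus matched with each other, and the remaining decompositions show that $(M,N)$ is relevant. Conversely, decompositions for $(M,N)$ extend to $(\widetilde M,\widetilde N)$ by matching the added summands.
\end{proof}

\noindent{\bf\underline{Proof of Proposition \ref{P:main}}}
\vskip 5pt

Let $\tau$ and $\tau'$ be the tempered terms of the Langlands data of $\pi$ and $\pi'$. They are also the tempered terms of data for $\pi_{\mathrm t}$ and $\pi'_{\mathrm t}$.

By Lemma \ref{L:small}(a), there is a unique tower $\mathcal V'$ of even level in which $\tau'$ occurs early. Each of $\pi'$ and $\pi'_{\mathrm t}$ occurs early in one of the two towers, and then $\tau'$ occurs early in the same tower. So both occur early in $\mathcal V'$. Let $\mathcal V$ be the tower obtained by adding $L$ to the members of $\mathcal V'$.

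Suppose that $\rmm(\pi,\pi')\neq0$. Take $V'\in\mathcal V'$ of level $0$, and put $\sigma':=\theta_{V'}(\pi')\neq0$. Since $\pi'$ is a quotient of $\Theta_W(\sigma')$, the left side of \eqref{seesaw} is non-zero. Hence $\Theta_{V'\oplus L}(\pi)\neq0$. So $\pi$ occurs early in $\mathcal V$, and therefore so does $\tau$. The same argument applies if $\rmm(\pi_{\mathrm t},\pi'_{\mathrm t})\neq0$. Consequently, if $\tau$ does not occur early in $\mathcal V$, both multiplicities vanish and the proposition holds.

Assume from now on that $\tau$ occurs early in $\mathcal V$. Choose $V'\in\mathcal V'$, put $V:=V'\oplus L$, and let $l$ be the level of $V$. Take $l$ so big that $V$ is large for $\pi$ and $\pi_{\mathrm t}$, that $V'$ is large for $\pi'$ and $\pi'_{\mathrm t}$, and that $M_i=N_i=0$ for $i\geq l-1$. Let $\sigma,\sigma_{\mathrm t}$ be the restrictions to $\rH^\circ(V)$ of the lifts of $\pi,\pi_{\mathrm t}$. Let $\sigma',\sigma'_{\mathrm t}$ be the restrictions to $\rH^\circ(V')$ of the lifts of $\pi',\pi'_{\mathrm t}$. By Theorem \ref{T:transfer}, these four representations are irreducible, and
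\begin{equation}\label{two}
\begin{aligned}
 \rmm(\pi,\pi')&=\dim\Hom_{\rH^\circ(V')}(\sigma,\sigma'),\\
 \rmm(\pi_{\mathrm t},\pi'_{\mathrm t})&=\dim\Hom_{\rH^\circ(V')}(\sigma_{\mathrm t},\sigma'_{\mathrm t}).
\end{aligned}
\end{equation}

Proposition \ref{P:data} applies to all four lifts. When $E=F$, Lemma \ref{L:det} shows that $\tau^\flat$ and ${\tau'}^\flat$ remain irreducible on the special orthogonal groups, so the data of Proposition \ref{P:data} restrict to data for these groups. In all cases, $\sigma$ and $\sigma_{\mathrm t}$ therefore have data with the same tempered term, and so do $\sigma'$ and $\sigma'_{\mathrm t}$. By Lemma \ref{L:label}, the pair $(\sigma,\sigma')$ satisfies the root number condition if and only if $(\sigma_{\mathrm t},\sigma'_{\mathrm t})$ does.

By Proposition \ref{P:data} again, the L-parameters of $\sigma$ and $\sigma'$ are associated with
\[
 (M\otimes\mu)\oplus(\chi\boxtimes S_l)\qquad\textrm{and}\qquad N\oplus(\chi\boxtimes S_{l-1}).
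\]
By Lemma \ref{L:relevant}, this pair is relevant if and only if $(M\otimes\mu,N)$ is. The same description holds for $\sigma_{\mathrm t}$ and $\sigma'_{\mathrm t}$, with $M$ and $N$ replaced by tempered parameters. The resulting pair is always relevant.

Apply Theorem \ref{T:bessel} to the two right-hand sides of \eqref{two}. If $(M\otimes\mu,N)$ is relevant, they are equal. If it is not, the first one is zero. This proves Proposition \ref{P:main}, and with it Theorem \ref{T:main}. \qed

\begin{thebibliography}{GGP2}

\bibitem[AGRS]{AGRS} A. Aizenbud, D. Gourevitch, S. Rallis and G. Schiffmann, \emph{Multiplicity one theorems}, Ann. of Math. 172 (2010).

\bibitem[At]{At} H. Atobe, \emph{The local theta correspondence and the local Gan--Gross--Prasad conjecture for the symplectic-metaplectic case}, Math. Ann. 371 (2018).

\bibitem[AG]{AG} H. Atobe and W. T. Gan, \emph{Local theta correspondence of tempered representations and Langlands parameters}, Invent. Math. 210 (2017).

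\bibitem[BLM]{BLM} I. Badulescu, E. Lapid and A. M\'inguez, \emph{Une condition suffisante pour l'irr\'eductibilit\'e d'une induite parabolique de $\GL(m,D)$}, Ann. Inst. Fourier 63 (2013).

\bibitem[BH]{BH} P. Baki\'c and M. Hanzer, \emph{Theta correspondence for $p$-adic dual pairs of type I}, J. Reine Angew. Math. 774 (2021).

\bibitem[Ch]{Ch} K. Y. Chan, \emph{Restriction for general linear groups: the local non-tempered Gan--Gross--Prasad conjecture (non-Archimedean case)}, J. Reine Angew. Math. 783 (2022).

\bibitem[CCZ]{CCZ} C. Chen, R. Chen and J. Zou, \emph{Fourier--Jacobi models for real symplectic-metaplectic groups: the basic case}, arXiv:2601.09062.

\bibitem[CCW]{CCW} R. Chen, J. Q. Chong and C. Wang, \emph{Non-tempered GGP conjecture for classical groups: the Bessel case}, arXiv:2611.20494.

\bibitem[CZ]{CZ} R. Chen and J. Zou, \emph{Big Theta equals small theta generically}, arXiv:2309.06343.

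\bibitem[GGP1]{GGP1} W. T. Gan, B. H. Gross and D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).

\bibitem[GGP2]{GGP2} W. T. Gan, B. H. Gross and D. Prasad, \emph{Branching laws for classical groups: the non-tempered case}, Compos. Math. 156 (2020).

\bibitem[GI1]{GI1} W. T. Gan and A. Ichino, \emph{Formal degrees and local theta correspondence}, Invent. Math. 195 (2014).

\bibitem[GI2]{GI2} W. T. Gan and A. Ichino, \emph{The Gross--Prasad conjecture and local theta correspondence}, Invent. Math. 206 (2016).

\bibitem[GI3]{GI3} W. T. Gan and A. Ichino, \emph{The Shimura--Waldspurger correspondence for $\mathrm{Mp}_{2n}$}, Ann. of Math. 188 (2018).

\bibitem[GSa]{GSa} W. T. Gan and G. Savin, \emph{Representations of metaplectic groups I: epsilon dichotomy and local Langlands correspondence}, Compos. Math. 148 (2012).

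\bibitem[GS]{GS} W. T. Gan and B. Sun, \emph{The Howe duality conjecture: quaternionic case}, in: Representation theory, number theory, and invariant theory, Progr. Math. 323 (2017).

\bibitem[GT]{GT} W. T. Gan and S. Takeda, \emph{A proof of the Howe duality conjecture}, J. Amer. Math. Soc. 29 (2016).

\bibitem[Gu]{Gu} M. Gurevich, \emph{On restriction of unitarizable representations of general linear groups and the non-generic local Gan--Gross--Prasad conjecture}, J. Eur. Math. Soc. 24 (2022).

\bibitem[Ku1]{Ku1} S. S. Kudla, \emph{On the local theta-correspondence}, Invent. Math. 83 (1986).

\bibitem[Ku2]{Ku2} S. S. Kudla, \emph{Notes on the local theta correspondence}, lecture notes (1996).

\bibitem[KR]{KR} S. S. Kudla and S. Rallis, \emph{On first occurrence in the local theta correspondence}, in: Automorphic representations, $L$-functions and applications, de Gruyter (2005).

\bibitem[MVW]{MVW} C. M\oe glin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291 (1987).

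\bibitem[Su]{Su} B. Sun, \emph{Multiplicity one theorems for Fourier--Jacobi models}, Amer. J. Math. 134 (2012).

\bibitem[SZ]{SZ} B. Sun and C.-B. Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. 28 (2015).

\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{Une variante d'un r\'esultat de Aizenbud, Gourevitch, Rallis et Schiffmann}, Ast\'erisque 346 (2012).

\end{thebibliography}

\end{document}
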